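\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\eps{\varepsilon}
\newcommand\calE{\mathcal{E}}
\newcommand\calL{\mathcal{L}}
\newcommand\calN{\mathcal{N}}
\newcommand\calQ{\mathcal{Q}}
\newcommand\calS{\mathcal{S}}
\newcommand\calW{\mathcal{W}}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\Div{div}
\DeclareMathOperator\Lip{Lip}
\DeclareMathOperator\tr{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand\step[2]{\par\smallskip\noindent\emph{Step #1: #2.}\ }
\begin{document}
\begin{center}
{\Large Smooth approximation of maps with finite Skyrme energy}\\[5mm]
Claude. Autonomous unpublished manuscript\\[5mm]
\begin{minipage}{0.8\textwidth}
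We prove a density result for maps from $\R^3$, or from a bounded Lipschitz subset of $\R^3$, into a closed manifold, whose gradient and $2\times2$ minors are square integrable. The approximating maps are smooth, take values in the same manifold, and their gradients and minors converge strongly in $L^2$. In particular, in the Skyrme and Faddeev models the infimum of the energy at given topological charge is the same over smooth maps as over all maps of finite energy. The proof combines a redistribution of volume in the domain, which controls the minors, with the mean curvature flow of area-decreasing graphs, which controls the gradient.
\end{minipage}
\end{center}
\tableofcontents

\section{Introduction and main result}

Topological solitons are sought as minimizers of an energy in a homotopy class. Homotopy classes consist of continuous maps, whereas the direct method works with maps which merely have finite energy. A density theorem links the two settings: it extends topological invariants and identities to the larger class, and it guarantees that enlarging the class does not lower the infimum.

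We study this question for the energy
\begin{equation}
\calE[u]:=\int_\Omega\big(|Du|^2+|\Lambda^2Du|^2\big)\,dx,\qquad u:\Omega\subseteq\R^3\to\calN\subset\R^m,
\end{equation}
where $\Lambda^2Du$ is the matrix of the $2\times2$ minors of $Du$. The choice $\calN=S^3$ gives the Skyrme model of nuclei, and $\calN=S^2$ the Faddeev model of knotted solitons. The second term is quartic in $Du$ but vanishes on matrices of rank one, so it gives no bound on $Du$ in $L^4$. The usual estimates for mollification and truncation need precisely such a bound.

For the Dirichlet term alone the picture is classical. Smooth maps are dense in $W^{1,2}(B^3;S^3)$ by \cite{BZ}, they are not dense in $W^{1,2}(B^3;S^2)$ by \cite{SU}, and general targets are treated in \cite{Be}. Maps of finite Faddeev energy are known to be $W^{1,2}$ limits of smooth maps, see \cite[Sect.~3]{GLZ}. Convergence in $W^{1,2}$, however, yields convergence of the minors only in $L^1$.

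The variational theory was therefore developed without a density theorem. After Esteban's work \cite{Es} on the Skyrme problem, Esteban and M\"uller \cite{EM} proved by a direct argument that maps of finite energy have integer degree. For the Faddeev model and the integrality of the Hopf invariant we refer to \cite{LY,AK,GLZ}. Giaquinta, Hong and Yin \cite{GHY} obtain density in a smaller class of maps. They record density in the class of all finite energy maps as an open question, and for this reason they introduce a relaxed energy. We answer the question in the affirmative, for every closed target.

\begin{theorem}\label{main}
Let $\calN\subset\R^m$ be a compact smooth submanifold without boundary, and let $\Omega$ be either $\R^3$ or a bounded open Lipschitz subset of $\R^3$. For every $u\in W^{1,2}_{\rm loc}(\Omega;\calN)$ with $\calE[u]<\infty$ there are $u_j\in C^\infty(\overline\Omega;\calN)$ such that
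\begin{enumerate}
\item[(i)] $u_j\to u$ in $L^2_{\rm loc}(\overline\Omega)$ and $Du_j\to Du$ in $L^2(\Omega)$;
\item[(ii)] $\Lambda^2Du_j\to\Lambda^2Du$ in $L^2(\Omega)$;
\item[(iii)] if $\Omega=\R^3$, then outside a compact set each $u_j$ equals the constant $u(\infty)\in\calN$ for which $u-u(\infty)\in L^6$.
\end{enumerate}
\end{theorem}

The proof treats the two terms of the energy one after the other. First we give up the gradient altogether. We truncate $u$ on a small set, and fill each Whitney cube of this set by a null-homotopy performed along a long tube. The tubes are too large for their cubes, but their total volume is small. We make room for them by a change of variables which loses only a bounded factor of volume over arbitrarily many scales. This gives Lipschitz approximations whose minors are controlled in $L^{7/4}$ (Proposition~\ref{trunc}). Since $7/4$ exceeds the scale invariant exponent $3/2$, a second change of variables turns this into a pointwise bound by local averages (Proposition~\ref{sup}).

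The gradient of the resulting map is under control only near the edges of a grid, or, after one more reparametrization, outside a thin neighborhood of the dual graph. We then let the graph of the map move by mean curvature, with respect to a conformal metric for which the map is area-decreasing. The flow preserves the bound on the minors. It also diffuses in more than one dimension, so that it hardly sees the neighborhood of a one-dimensional set. Hence after a short time the gradient bound holds everywhere (Proposition~\ref{flow}). The approximations so obtained are dominated by maximal functions, and strong convergence follows by a gluing argument.

Section~\ref{s:cons} contains applications of Theorem~\ref{main}. Section~\ref{s:tech} provides the tools, namely grids, changes of variables and the flow; the earlier work on which each of them rests is indicated there. The construction is carried out in Section~\ref{s:proof}.

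\section{Consequences of the density theorem}\label{s:cons}

For $u:\R^3\to S^3$ of finite energy, the \emph{charge} of $u$ is its degree $(2\pi^2)^{-1}\int u^*\omega_{S^3}$. For $u:\R^3\to S^2$ it is the Hopf invariant $(16\pi^2)^{-1}\int A\cdot B$, where $B$ is the vector field dual to $u^*\omega_{S^2}$ and $A:=\operatorname{curl}(-\Delta)^{-1}B$.

\begin{corollary}
Let $\calN=S^3$ or $\calN=S^2$, and $d\in\Z$. The infimum of $\calE$ over all finite energy maps $\R^3\to\calN$ of charge $d$ equals the infimum over those which are smooth and constant outside a compact set.
\end{corollary}
\begin{proof}
Let $u_j\to u$ be as in Theorem~\ref{main}. The $3\times3$ minors are sums of products of entries of $Du_j$ and of $\Lambda^2Du_j$, so they converge in $L^1$ and the degrees converge. For $\calN=S^2$ we have $B_j\to B$ in $L^1\cap L^2$, and the Hopf integral is continuous on $L^{3/2}$ by the Hardy--Littlewood--Sobolev inequality. The charges of the $u_j$ are integers, so they eventually equal that of $u$. Moreover $\calE[u_j]\to\calE[u]$.
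\end{proof}

The result is also of interest without a constraint, in a class which arises in nonlinear elasticity.

\begin{corollary}
Let $\Omega\subset\R^3$ be a bounded open Lipschitz set, and let $u\in W^{1,2}(\Omega;\R^3)$ with $\operatorname{cof}Du\in L^2$. Then there are $u_j\in C^\infty(\overline\Omega;\R^3)$ with $u_j\to u$ in $W^{1,2}$ and $\operatorname{cof}Du_j\to\operatorname{cof}Du$ in $L^2$.
\end{corollary}
\begin{proof}
Projecting onto large balls and using dominated convergence, we may assume $|u|\le L$. Apply Theorem~\ref{main} to the map $(u,\sqrt{4L^2-|u|^2})$, which takes values in a sphere, and drop the last component.
\end{proof}

\section{Technical results}\label{s:tech}

We assume $m\ge3$ and fix $q:=7/4$, so that $2q-3=1/2$. Constants $C,c>0$ depend only on $m$ unless otherwise stated. We write $Jv$ for the product of the two largest singular values of $Dv$, which is comparable to $|\Lambda^2Dv|$. For maps on surfaces the tangential derivative is meant. Cubes are closed and parallel to the axes, $\ell(Q)$ is the side of $Q$, and $aQ$ is the concentric cube of side $a\ell(Q)$. The family of the $N^3$ equal subcubes of $Q$ is $\calS_N(Q)$, and $\iota_R:R\to\frac12R$ is the homothety. Finally, $M$ is the uncentered maximal operator over cubes, and $u_B$ is the mean of $u$ on $B$.

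\subsection{Grids in general position}

A family $\calQ$ of non-overlapping dyadic cubes is \emph{graded} if its union contains $10Q$ for each $Q\in\calQ$, and $\ell(Q)\le4\ell(Q')$ whenever $10Q\cap10Q'\ne\emptyset$. Its \emph{faces} are the two-dimensional sets $Q\cap Q'$. Its \emph{$1$-skeleton} is the union of their boundaries, which the vertices of the cubes cut into \emph{edges}. The \emph{Whitney cubes} of a bounded open set $G$ are the maximal dyadic cubes with $100Q\subset G$. They form a graded family, and so do their subcubes $\calS_N(Q)$ if $N$ is a power of two.

\begin{lemma}\label{generic}
Let $\calQ'$ be a finite subset of a graded family $\calQ$, and let $\kappa>0$ be small. For each $Q\in\calQ'$ let at most $C$ pairs $(\mu,f)$ be given, with $\mu$ a probability measure on $\frac32Q$ and $f\ge0$ Borel. Then there is a diffeomorphism $\Psi$ of $\R^3$, equal to the identity outside $\bigcup_{\calQ'}2Q$, with $|D\Psi-{\rm Id}|\le C\kappa$ and $|\Psi(x)-x|\le C\kappa\ell(Q)$ on each $Q\in\calQ$, such that for all the given pairs
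\[
\int f\circ\Psi\,d\mu\le C_\kappa\fint_{3Q}f\,dx .
\]
\end{lemma}
\begin{proof}
Let $\Psi(x):=x+\kappa\sum_{\calQ'}\ell(Q)\chi_Q(x)\xi_Q$, where $\chi_Q$ is a cutoff between $\frac32Q$ and $2Q$, and the $\xi_Q$ are independent and uniform in the unit ball. The inequalities hold in expectation by Fubini's theorem. For an absolute constant $n$, each left-hand side depends on at most $n$ variables, and each variable enters at most $n$ of them. Fix the variables one at a time. By Markov's inequality, with probability at least $1/2$ a given choice increases none of the conditional expectations by more than a factor $2n$. Each of them is affected at most $n$ times.
\end{proof}

The admissible $\xi$ form a set of positive measure, so we may impose in addition any property which holds for almost every $\xi$. We shall use the following one, which follows from Fubini's theorem applied to a rapidly converging sequence of mollifications. If $u\in W^{1,2}$ and $P$ is a given Lipschitz map from a cube or a segment into $Q\in\calQ'$, then $u\circ\Psi\circ P$ belongs to $W^{1,2}$ and obeys the chain rule.

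The next lemma combines the opening technique of \cite{BL,BPVS} with Moser's construction \cite{Mo}.

\begin{lemma}\label{faces}
Let $\calQ'\subset\calQ$ and $\kappa$ be as above, and let $v$ be smooth. There is a smooth $v'$, equal to $v$ outside $\bigcup_{\calQ'}3Q$, such that
\begin{align}
\sup_QJv'&\le C_\kappa\sup_{3Q}Jv&&\text{for }Q\in\calQ,\label{f1}\\
\sup_{\partial Q}\,(Jv')^q+\fint_Q(Jv')^q&\le C_\kappa\fint_{3Q}(Jv)^q&&\text{for }Q\in\calQ'.\label{f2}
\end{align}
Here $Jv'$ refers to the full derivative. Near the $1$-skeleton, $v'$ is the composition of $v$ with a $C_\kappa$-Lipschitz map which moves the points of $Q$ by at most $C\kappa\ell(Q)$.
\end{lemma}
\begin{proof}
For $d=0,1,2$ let $P_d(x):=x-\sum_S\chi_S(x)(x-\pi_Sx)$, where $S$ runs through the vertices, edges or faces, respectively, of the cubes of $\calQ'$, and $\pi_S$ is the orthogonal projection onto the affine hull of $S$. Fix $\kappa\gg c_0\gg c_1\gg c_2$, and measure lengths in units of the local side length. We choose smooth cutoffs $\chi_S$, with disjoint supports for given $d$, vanishing at distance $2c_d$ from $S$ and equal to one within distance $c_d$ of $S$, except, when $d\ge1$, within distance $c_{d-1}/100$ of $\partial S$. Then $P:=P_0\circ P_1\circ P_2$ has rank at most one within distance $c_1/10$ of these edges. Near the rest of each face it does not depend on the normal variable.

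Let $v_1:=v\circ\Psi\circ P$. We apply Lemma~\ref{generic} to $f=(Jv)^q$ and to the images under $P$ of the normalized measures on cubes and faces. Then the means of $(Jv_1)^q$ over $Q\in\calQ'$ and over its faces are bounded by the right-hand side of \eqref{f2}.

Consider such a face, rescaled to unit size, with tangential variable $y$ and normal variable $z$. There is a smaller square $F$ such that $v_1(y,z)=w(y)$ on $F\times[-c_2/10,c_2/10]$, and $Jv_1=0$ on the face outside a compact subset of the interior of $F$. Let $\alpha:=\|Jw\|_{L^q(F)}$; if $\alpha=0$ we change nothing. Otherwise choose smooth $f_0,f_1\ge\alpha$, equal to $\alpha$ near $\partial F$, with
\[
f_0\ge Jw,\quad\|f_0\|_{L^q}+\sup f_1\le C\alpha,\quad\sup f_0\le C\sup Jw,\quad\textstyle\int f_0=\int f_1 .
\]
Bogovski\u\i's formula gives $Y\in C_c^\infty$ with $\Div Y=f_1-f_0$ and $\|Y\|_{L^p}\le C\|f_1-f_0\|_{L^p}$ for $p=q,\infty$. With $f_s:=(1-s)f_0+sf_1$ and $dy$ the area form, the form
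\[
\omega:=f_s\,dy+ds\wedge(Y\lrcorner\,dy)
\]
on $F\times[0,1]$ is closed, and its kernel is spanned by $\partial_s-Y/f_s$. Let $(\Xi(y,s),0)$ be the initial point of the integral curve of this field through $(y,s)$. Then $\Xi^*(f_0\,dy)=\omega$, and $\Xi(y,s)=y$ near $\partial F$. Set $v'(y,z):=w(\Xi(y,s(z)))$, where $s$ is a cutoff equal to one near $z=0$. We obtain $Jv'\le C_\kappa(f_0+f_1+|Y|)(y)$ in the prism and $Jv'\le f_1$ on $\{z=0\}$. Doing this on every face proves \eqref{f1} and \eqref{f2}.
\end{proof}

We shall also use a grid in the target, as in the deformation theorem of \cite{FF}. Let $Z\subset\R^m$ be the set of points with at least two coordinates in $h/2+h\Z$. For $y\in[-h/2,h/2]^m\setminus Z$, let $|y_i|$ be the largest and $y^*$ the second largest modulus of a coordinate, and put
\[
\Pi(y):=\operatorname{sgn}(y_i)\,\frac h2\,\frac{|y_i|-y^*}{h/2-y^*}\,e_i .
\]
Extended equivariantly, $\Pi$ retracts $\R^m\setminus Z$ onto the lattice graph of $h\Z^m$. It satisfies $|\Pi(y)-y|\le Ch$, $\operatorname{rank}D\Pi\le1$ and $|D\Pi|\le Ch/\dist(\cdot,Z)$. It maps a small loop around a regular point of $Z$ to the boundary of a lattice square. Let the grid be translated at random. Since $q<2$, and by the area formula, for every $y$ and every Lipschitz map $w$ on a surface we have
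\begin{equation}\label{ff}
\mathbb E\,|D\Pi(y)|^q\le C,\qquad\mathbb E\,\#w^{-1}(Z)\le Ch^{-2}\int Jw .
\end{equation}

\subsection{Redistribution of volume}

We say that a map has \emph{type $(t,\Lambda)$} if it is a restriction of $t\psi$, where $t>0$ and $\psi$ is the time-one map of a vector field $X_s$ on $\R^3$ with $\int_0^1\Lip(X_s)\,ds\le\Lambda$. Such a $\psi$ is $e^\Lambda$-bilipschitz. The type is unchanged under conjugation by homotheties. Under composition the first entries multiply and the second ones add. If $\phi$ has type $(t,\Lambda)$, then
\begin{equation}\label{weight}
\int_{\phi(A)}\big(J(v\circ\phi^{-1})\big)^q\le t^{-1/2}e^{7\Lambda}\int_A(Jv)^q .
\end{equation}

We start from a one-sided divergence inequality. An estimate of this kind, also obtained by duality, appears in \cite[Sect.~4]{QS}. The combination of a weak $L^1$ bound with positivity is taken from \cite{DPR}. For related problems on the stretching of measurable sets see \cite{FK,Ga}. We give the proofs because the dependence on $\delta$ is essential here.

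\begin{lemma}\label{div}
Let $Q$ be the unit cube, $S\subset Q$ measurable and $\delta\in(0,1/2]$. There is a field $X$, vanishing outside $Q$, with $\Lip(X)\le C\log(1/\delta)$ and $\Div X\ge\chi_S-|S|-\delta$ almost everywhere in $Q$.
\end{lemma}
\begin{proof}
The divergences of the $L$-Lipschitz fields vanishing outside $Q$ form a weakly compact convex subset of $L^2(Q)$. If none of them satisfies the inequality, separation gives $\mu\in L^2(Q)$ with $\mu\ge0$, $\int\mu=1$ and
\begin{equation}\label{sep}
L\alpha<\int_S(\mu-1)-\delta,\qquad\alpha:=\sup_{\Lip(X)\le1}\int\mu\Div X .
\end{equation}
We claim that $|\{|\mu-1|>s\}|\le C\alpha/s$ for $s>0$. By the Hahn--Banach theorem, $\nabla\mu=\Div A$ in the interior of $Q$, for a matrix-valued measure $A$ of mass at most $C\alpha$. By dilation and mollification it suffices to treat smooth $\mu$ and $A$. Let $\mathcal B$ be Bogovski\u\i's operator, so that $\Div\mathcal Bg=g-\omega\int g$ for a fixed bump function $\omega$. Then $\mu-\int\mu\omega=(D\mathcal B)^*A$. The operator $D\mathcal B$ is of Calder\'on--Zygmund type (see \cite{DRS}), so its adjoint maps $L^1$ to weak $L^1$. Further, $\omega-1$ is the divergence of a Lipschitz field vanishing on $\partial Q$, so that $|\int\mu\omega-1|\le C\alpha$. This proves the claim. As $\mu\ge0$,
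\[
\int_S(\mu-1)\le\int(\mu-1)_+=\int(1-\mu)_+\le\delta+\int_\delta^1\frac{C\alpha}s\,ds,
\]
which contradicts \eqref{sep} if $L\ge C\log(1/\delta)$.
\end{proof}

\begin{lemma}\label{elastic}
Let $\delta\in(0,1/2]$, $K\ge1$, and let $0\le\rho\le K$ on a cube $Q$, with $\fint_Q\rho\le1$. There is a map $\psi$ of type $(1,C\log(1/\delta)\log(K/\delta))$, equal to the identity outside $Q$, with $\det D\psi\ge(1-\delta)\rho$ almost everywhere in $Q$.
\end{lemma}
\begin{proof}
Let $|Q|=1$, $\delta':=\delta/2$, $L:=C\log(1/\delta')$ and $b(s):=(1-\delta')^{-1}+Ke^{-(1-\delta')s}$. Let $e(s)$ be the minimum of $\int_Q(\rho-b(s)\det D\psi)_+$ among flows of fields which vanish outside $Q$ and satisfy $\int\Lip\le Ls$. These flows form a compact set for uniform convergence, and determinants are weakly continuous. Hence the minimum exists and $e$ is lower semicontinuous. Clearly $e(0)=0$.

Let $\psi$ be a minimizer at $s$. Put $\rho':=(\rho/\det D\psi)\circ\psi^{-1}$ and $S:=\{\rho'\ge b(s)\}$, so that $|S|\le1/b(s)$. Let $X$ be given by Lemma~\ref{div} for $S$ and $\delta'$, and let $\psi_\tau$ be its flow. Then, in $L^1$,
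\[
b(s+\tau)\det D\psi_\tau=b(s)+\tau\big(b'(s)+b(s)\Div X\big)+o(\tau).
\]
Since $b'=1-(1-\delta')b$, the bounded function in parentheses is nonnegative on $S$. Testing with $\psi_\tau\circ\psi$ gives
\[
e(s+\tau)\le\int_Q\big(\rho'-b(s+\tau)\det D\psi_\tau\big)_+\le e(s)+o(\tau).
\]
With lower semicontinuity this implies $e\equiv0$. We conclude by taking $s=C\log(K/\delta)$, for which $b(s)\le(1-\delta)^{-1}$.
\end{proof}

The distortion produced by Lemma~\ref{elastic} can be removed on small cubes at a polynomial cost.

\begin{lemma}\label{straight}
Let $Q$ be the unit cube, let $\psi$ have type $(1,\log D)$, and let $\sigma\in(0,1/2)$. For $R\in\calS_N(Q)$ let $a_R:R\to\psi(Q)$ be either a homothety onto a cube, or a positive diagonal affine map onto a box followed by $\psi$. Assume that the sides of these cubes and boxes, and the distances of the sets $a_R(R)$ from each other and from $\partial\psi(Q)$, are at least $\sigma$. Then there is a $(DN/\sigma)^C$-bilipschitz homeomorphism $\tilde\psi:Q\to\psi(Q)$ with $\tilde\psi=\psi$ on $\partial Q$ and $\tilde\psi\circ\iota_R=a_R$ for all $R$.
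\end{lemma}
\begin{proof}
Call a positive quantity \emph{controlled} if it and its inverse are at most $(DN/\sigma)^C$. We use two moves: a diagonal affine map between nested concentric boxes, extended by the identity outside a neighborhood of the larger one; and the translation of a small ball along a segment, extended by the identity outside a cylinder. Both are compositions of maps which are increasing and piecewise affine on a family of parallel lines, cut off by convex combination with the identity. Their bilipschitz constants are controlled if all the lengths involved are.

Let $x_R$ be the center of $R$ and $y_R:=\psi^{-1}(a_R(x_R))$. Pick independent uniform points $z_R\in\frac12Q$. The distance between $[x_R,z_R]$ and $[x_{R'},z_{R'}]$ is at least $\frac13|\det(x_{R'}-x_R,z_R-x_R,z_{R'}-x_{R'})|$. This is less than $\tau$ with probability at most $C(\tau/|x_R-x_{R'}|)^{1/2}$. Thus for some choice the segments $[x_R,z_R]$ have controlled mutual distances, and so have the segments $[z_R,y_R]$. We shrink each $\frac12R$ to a small cube of controlled size, and carry it first to $z_R$ and then to $y_R$. If $a_R$ is of the second kind, we expand the small cube to the prescribed box.

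Next we apply a modification of $\psi$. For $a_R$ of the first kind let $y_R(s)$ be the trajectory of $y_R$, and replace the generating field $X_s$ by
\[
X_s(x)-\sum_R\chi\Big(\frac{x-y_R(s)}\rho\Big)\big(X_s(x)-X_s(y_R(s))\big),
\]
with $\chi$ a cutoff between $B_1$ and $B_2$, and $\rho$ small and controlled. This multiplies $\Lip(X_s)$ by at most $C$. The new flow is a translation on $B(y_R,\rho)$ and agrees with $\psi$ outside the balls $B(y_R,2D\rho)$. Finally we expand the translated cubes to the cubes $a_R(R)$.
\end{proof}

The following statement is the main result of this subsection. It enlarges many cubes at once, almost conformally, and wastes only a fraction $\delta$ of the volume.

\begin{proposition}\label{place}
Let $\gamma\in(0,1)$ and $\delta\in(0,1/4]$. There is a power of two $N\le\Gamma:=\exp(C_\gamma\log^2\delta)$ with the following property. Let $Q_i$ be finitely many non-overlapping cubes in a cube $Q$. Let numbers $t_R\ge2$ be given for $R\in\bigcup_i\calS_N(Q_i)$, with
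\begin{equation}\label{demand}
\sum_{R\subset Q_i}t_R^3|R|\le\delta^{-1}|Q_i|\quad\text{for all }i,\qquad\sum_Rt_R^3|R|\le(1-\delta)|Q| .
\end{equation}
Then there is a $\Gamma$-bilipschitz homeomorphism $\phi$ of $Q$, equal to the identity on $\partial Q$, such that each $\phi_R:=\phi\circ\iota_R$ has type $(t_R,\gamma\log t_R)$ and satisfies $\det D\phi_R\ge t_R^3$.
\end{proposition}
\begin{proof}
Let $d_i:=(1+\delta/2)\sum_{R\subset Q_i}t_R^3|R|/|Q_i|\in[1,2/\delta]$. Lemma~\ref{elastic}, used with $\delta/4$, gives $\psi$ of type $(1,\log D)$, $D:=\exp(C\log^2\delta)$, with $\det D\psi\ge d_i$ on $Q_i$. We set $\phi:=\psi$ outside the $Q_i$. Fix $i$ and rescale $Q_i$ to the unit cube. The numbers $p_R:=t_R^3|R|/d_i$ have sum at most $1-\delta/3$. Let $\theta:=D^{-C_1}$ with $C_1$ large. Call $R$ heavy if $p_R>\theta$, and light otherwise.

To the heavy cubes, of which there are at most $1/\theta$, we assign boxes of volume $p_R$ with a square base of side $1-c\delta$. We stack them in $Q_i$ with gaps $c\delta\theta$. This leaves a slab $B\subset Q_i$ with $|B|\ge\sum_{\rm light}p_R+\delta/6$. Let $a_R$ be the diagonal map of $R$ onto its box, followed by $\psi$. Then $\det Da_R\ge t_R^3$. Since $t_R=N(p_Rd_i)^{1/3}\ge N\theta^{1/3}$, the map $a_R$ has type $(t_R,C\log(1/\theta))$. We fix $N$ comparable to $\theta^{-C/\gamma}$, so that $C\log(1/\theta)\le\gamma\log t_R$.

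The $b$-neighborhood of $\partial\psi(B)$ has volume at most $CD^4b$ if $b\le1/D$. Take a grid of side $b:=c\delta D^{-4}$. Its cubes contained in $\psi(B)$ have total volume at least $d_i(\sum_{\rm light}p_R+\delta/8)$. We use them as bins for cubes of side $(1+c\delta)t_R\ell(R)$, $R$ light. These sides are at most $x:=2(\theta d_i)^{1/3}$, and $x\le c\delta b$ by the choice of $C_1$. By \cite{MM}, cubes of side at most $x$ and total volume at most $(b-x)^3$ can be packed into a cube of side $b$. Filling the bins one after the other, we thus waste a fraction at most $Cc\delta$ of each, and all the cubes fit. For light $R$, let $a_R$ be the homothety of ratio $t_R$ onto the cube concentric with the packed one. Lemma~\ref{straight} now defines $\phi$ on $Q_i$.
\end{proof}

In this situation, let $O$ equal $\iota_R^{-1}$ on each $\frac12R$, the radial projection onto $\partial R$ on $R\setminus\frac12R$, and the identity elsewhere. We call $\Phi:=O\circ\phi^{-1}$ the \emph{associated reparametrization}. It is $C\Gamma$-Lipschitz and equals $\phi_R^{-1}$ on $\phi_R(R)$. It maps no other point into the interior of $R$.

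\subsection{Regularization by mean curvature flow}

The evolution of the volume element and the long-time existence argument below are due to Wang \cite{Wa}, and the preservation of the area-decreasing condition to Tsui and Wang \cite{TW}. Evolving background metrics are treated in \cite{LTW}, and the flat case of \eqref{super} can be found in \cite[Lemma~3.1]{Wan}. We repeat the computations in our setting. The additional observation is that the initial gradient is irrelevant near a one-dimensional set.

\begin{proposition}\label{flow}
For every $C_0$ there are $\eta,C>0$ with the following property. Let $r>0$ be a smooth function on a flat $3$-torus, smaller than the injectivity radius, with $|Dr|+r|D^2r|\le C_0$. Let $\Sigma$ be a set whose intersection with each ball $B(x,r(x))$ is covered by $C_0/\eta$ balls of radius $\eta r(x)$, and put $A(x):=B(x,r(x))\setminus\Sigma$. Let $v_0$ be a smooth map into $\R^m$ with $Jv_0\le\eps^2/r^2$. Then there is a smooth $v$ such that, at every $x$,
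\[
Jv\le C\frac{\eps^2}{r^2},\qquad|Dv|\le C\Big(\frac\eps r+\sup_{A(x)}|Dv_0|\Big),\qquad\dist\big(v(x),v_0(A(x))\big)\le C\eps .
\]
\end{proposition}
\begin{proof}
Scaling the target, we assume $\eps=1/2$. Let $\hat g_t:=e^{2Kt}r^{-2}dx^2$. Its connection $\nabla$ does not depend on $t$, and for $t\ge0$ its curvature is bounded in terms of $C_0$. With $g:=\hat g_t+dv\cdot dv$ we solve
\[
\calL v=0,\qquad\calL:=\partial_t-g^{ij}\nabla_i\nabla_j,\qquad v(\cdot,0)=v_0 .
\]
This is the mean curvature flow of the graph of $v$, and it has a smooth solution for a short time. We take components in $\hat g_t$-orthonormal frames. At a given point we arrange $v_k^\alpha=\sigma_k\delta_k^\alpha$ with $\sigma_1\ge\sigma_2\ge\sigma_3\ge0$. Set $a_i:=(1+\sigma_i^2)^{-1}$, and $a_\alpha:=1$ for $\alpha>3$. Differentiating the equation gives
\begin{equation}\label{dv}
\calL v_k^\alpha=-2\sum_{i,j}a_ia_j\sigma_j\,v^j_{ik}v^\alpha_{ij}+\sum_l(\beta_{kl}-K\delta_{kl})v_l^\alpha,
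\end{equation}
where $\beta$ is a contraction of the curvature with $g^{-1}$. We fix $K$ larger than a bound for $|\beta|$.

\step1{The condition $\sigma_1\sigma_2<1$ is preserved}
Suppose that $\sigma_1\sigma_2=1$ at some point for the first time. There $a_1+a_2=1$. Extend the frame $e_i$ by radial parallel transport, and let $E_k:=e_k+s_ke_3$ for $k=1,2$, with $s_k$ linear in normal coordinates. The function
\[
G:=\log|dv(E_1)\wedge dv(E_2)|-\log|E_1\wedge E_2|
\]
is nonpositive up to this time and vanishes at the point. Hence $\nabla G=0$ and $\calL G\ge0$ there. On the other hand, \eqref{dv} yields
\[
\calL G=\beta_{11}+\beta_{22}-2K+\sum_ia_i(I_i+I_{i1}+I_{i2}),
\]
where
\[
I_i=\sum_{j,k\le2}(2a_j-1)\frac{v^j_{ik}v^k_{ij}}{\sigma_j\sigma_k},\qquad I_{ik}\le-2bxy-2sy-\Big(x+\frac{\sigma_3}{\sigma_k}s\Big)^2+s^2,
\]
with the abbreviations $x:=v^3_{ik}/\sigma_k$, $y:=v^k_{i3}/\sigma_k$, $b:=a_3\sigma_3\sigma_k$ and $s:=\partial_is_k$. In $I_{ik}$ we dropped the terms $-(v^\alpha_{ik}/\sigma_k)^2$ with $\alpha>3$. The condition $\nabla G=0$ reads $v^1_{i1}/\sigma_1=-v^2_{i2}/\sigma_2$, so $a_1+a_2=1$ gives $I_i=0$. The choice $s:=-bx$ gives $I_{ik}\le(b^2-a_3^2)x^2\le0$. Thus $\calL G<0$, a contradiction.

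\step2{The volume element}
Let $F:=\frac12\sum_k\log(1+\sigma_k^2)$ and $h^\alpha_{ik}:=\sqrt{a_\alpha a_ia_k}\,v^\alpha_{ik}$. From \eqref{dv} and Step~1,
\begin{align*}
-\calL F&\ge|h|^2+\sum_{i,j,k}\sigma_j\sigma_kh^j_{ik}h^k_{ij}\\
&\ge\sum_{\alpha>3}|h^\alpha|^2+\sum_{i,k}(1+\sigma_k^2)(h^k_{ik})^2+\frac12\sum_i\sum_{j<k}(h^j_{ik}+h^k_{ij})^2 .
\end{align*}
Now $2h^k_{ij}=(h^k_{ij}+h^j_{ik})+(h^k_{ji}+h^i_{jk})-(h^j_{ki}+h^i_{kj})$, and $|\nabla F|_g^2=\sum_i(\sum_k\sigma_kh^k_{ik})^2$. Therefore
\begin{equation}\label{super}
\calL F\le-c|h|^2-\tfrac13|\nabla F|_g^2,\qquad\calL e^{-F/3}\ge0 .
\end{equation}
In particular $dv$ stays bounded on finite time intervals.

The solution exists for all times. Otherwise $|\nabla^2v|$ blows up, by Schauder theory. Rescaling at its running maxima gives an ancient Euclidean flow of entire graphs, with bounded $Dv$ and $D^2v$, with $|D^2v|(0,0)=1$, and obeying \eqref{super}. Let $\rho$ be the backward heat kernel centered at the point of the graph over $(0,0)$. The weighted monotonicity formula \cite{EH} gives $\frac d{dt}\int F\rho\le-c\int|h|^2\rho$. As $F$ is bounded, $|t_j|\int|h|^2\rho\to0$ along some $t_j\to-\infty$. The graphs at time $t_j$, scaled by $|t_j|^{-1/2}$, then converge along a subsequence to a plane, with strong convergence of the gradients. The nonincreasing quantity $\int\rho\ge1$ is therefore identically one. So the flow is self-similar, and being smooth at $(0,0)$ it is flat. This is a contradiction.

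\step3{A comparison principle}
Fix a point, and use Euclidean coordinates in which it is the origin and $r(0)=1$. We claim that there are $\rho,\tau,\eta>0$, depending only on $C_0$, such that every smooth $z$ on $\overline B_\rho\times[0,\tau]$ satisfies
\begin{equation}\label{comp}
z\le1,\quad\calL z\le0,\quad z(\cdot,0)\le0\text{ off }\Sigma\qquad\Longrightarrow\qquad z(0,\tau)\le\tfrac12 .
\end{equation}
By Step~1, $a_i+a_j\ge1$ for $i\ne j$, whence $a_1+a_2+a_3\ge3/2$. For small $\rho$ and $\tau$ we can thus write $\calL=\partial_t-a^{ij}\partial_{ij}-b\cdot D$ on the cylinder, with $0\le(a^{ij})\le1.1$, $\tr a\ge1.4$ and $|b|\le C$. For $s:=t+\eta^2\le2\tau$ and $U(x,t):=s^{-0.55}e^{-|x|^2/(5s)}$, each translate of $U$ satisfies
\[
\frac{\calL U}U\ge\frac{0.56-0.55}s+\frac{5-4.4}{25}\,\frac{|x|^2}{s^2}-\frac{C|x|}s\ge0
\]
if $\tau$ is small. Let $x_i$ be the centers of the balls covering $\Sigma$. By the maximum principle,
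\[
z\le2\eta^{1.1}\sum_iU(x-x_i,t)+\frac{|x|^2+Ct}{\rho^2}.
\]
Hence $z(0,\tau)\le2C_0\eta^{0.1}\tau^{-0.55}+C\tau/\rho^2$. Choosing first $\rho$, then $\tau$, then $\eta$ proves \eqref{comp}.

\step4{Conclusion}
We take $v(\cdot,\tau)$. Step~1 bounds $Jv$. Let $F_0:=\sup_{A(0)}F(\cdot,0)$. By \eqref{super} we may apply \eqref{comp} to $z:=1-e^{(F_0-F)/3}$, which gives $F(0,\tau)\le F_0+3\log2$. Since $\sigma_2,\sigma_3\le1$, this is the gradient bound. Finally, let $d>0$ be the distance of $y:=v(0,\tau)$ from $v_0(A(0))$, and let $\chi\in C_c^\infty(B_1;[0,1])$ with $\chi(0)=1$. Since $\calL v=0$ and $|dv|_g^2\le3$, we may apply \eqref{comp} to $z:=\chi((v-y)/d)-Ct/d^2$. This gives $d\le C$.
\end{proof}

\section{Proof of the density theorem}\label{s:proof}

\subsection{Explicit fillings of a square and of a cube}

\begin{lemma}\label{square}
Let $F$ be the unit square, $\lambda\ge1$, and let $w_0:F\to\R^m$ be smooth with $\int_FJw_0\le\lambda$. Every $\lambda$-Lipschitz monotone reparametrization $\alpha$ of $w_0|_{\partial F}$ has an extension $w$ to $F$ with $\Lip(w)\le C\lambda$ and $Jw\le C\lambda$.
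\end{lemma}
\begin{proof}
Call a homotopy of loops admissible if its Lipschitz constant and its Jacobian are at most $C\lambda$. It suffices to contract $\alpha$ by a bounded number of admissible homotopies. Two $C\lambda$-Lipschitz parametrizations of a curve are admissibly homotopic, by interpolating arclength. So are two $C\lambda$-Lipschitz loops which are homotopic in a graph with fixed base point, by using geodesics in the universal cover.

We use \eqref{ff} with $h=1$. For a suitable translation, $w_0$ meets $Z$ transversally in at most $C\lambda$ interior points, and $\Pi\circ\alpha$ has length at most $C\lambda$. After a reparametrization both $\alpha$ and $\Pi\circ\alpha$ are $C\lambda$-Lipschitz, and the linear homotopy between them is admissible. We arrive at a lattice loop of length at most $C\lambda$ which is a product of at most $C\lambda$ conjugates of boundaries of lattice squares. By van Kampen's lemma \cite[Ch.~V]{LS}, it is the image of the boundary loop of a simply connected planar square complex, with at most $n\approx\lambda$ edges, under a combinatorial map into the lattice.

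Fix a spanning tree of this complex and walk along the boundary loop. If the next edge is in the tree, advance. If not, it lies on exactly one remaining square; remove both, which replaces the edge in the loop by the three other sides. After at most $3n$ moves the loop lies in the tree, where it contracts admissibly.

It remains to parametrize the moves. Let $c$ be the current loop, traversed at unit speed and extended constantly to $\R$, and let $c([i,i+1])$ be the next edge. We represent this state by $s\mapsto c(i+\varphi(s))$, $s\in[0,3]$, where $\varphi$ is piecewise affine with values $-2n,0,1,2n+1$ at $0,1,2,3$. Each move is given time $1/(3n)$. Advancing means increasing $i$ continuously by one. Removing a square means sweeping across it for $s\in[1,2]$, and then sliding the two additional edges along the new loop into $[2,3]$. All derivatives are bounded by $Cn$. The Jacobian vanishes except in the sweeps, where $|\partial_s|\le C$.
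\end{proof}

To fill a cube with such boundary data we shall use volume $\lambda^2$. The coiling of a long tube in the next proof is in the spirit of Guth's snake map \cite{Gu}.

\begin{lemma}\label{cube}
There is $\beta\in(0,1/21)$ such that the following holds for large $\lambda$. Let $Q$ be the unit cube, and let $w:\partial Q\to\R^m$ satisfy $\Lip(w)\le C\lambda$ and $Jw\le C\lambda$. Let $\phi$ have type $(\lambda^{2/3},\beta\log\lambda)$, with $|\phi(Q)|\ge c\lambda^2$. Then $w\circ\phi^{-1}$ has a Lipschitz extension $V$ to $\phi(Q)$ with $\int_{\phi(Q)}(JV)^q\le C'\lambda^2$.
\end{lemma}
\begin{proof}
Let $t:=\lambda^{2/3}$, $D:=\lambda^\beta$ and $N:=\lceil D^5\rceil$. The set $t^{-1}\phi(Q)$ contains $N^3$ cubes of a grid of side $c/N$, because the $(1/N)$-neighborhood of its boundary has volume at most $C/D$. We take their halves as targets in Lemma~\ref{straight}. This gives $\tilde\phi:Q\to\phi(Q)$, equal to $\phi$ on $\partial Q$, such that $t^{-1}\tilde\phi$ is $\lambda^{C\beta}$-bilipschitz, and $\tilde\phi$ is a homothety of ratio $ct$ on each component of $A:=\bigcup_{R\in\calS_N(Q)}\frac12R$. Let $n\approx\lambda^{1/6}$ be a multiple of $100N$. We shall extend $w$ to a map $V_0$ on $Q$ with
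\begin{equation}\label{V0}
\int_A(JV_0)^q\le C\lambda^{4q/3},\qquad\int_{Q\setminus A}(JV_0)^q\le C\lambda^{4q/3}N^2n^{-2}.
\end{equation}
Since $t^{3-2q}\lambda^{4q/3}=\lambda^2$, the map $V:=V_0\circ\tilde\phi^{-1}$ then satisfies $\int(JV)^q\le C\lambda^2(1+\lambda^{C\beta-1/3})$, which suffices for small $\beta$.

In $Q\setminus\frac34Q$ we compose $w$ with a fixed Lipschitz homotopy of $\partial Q$, so that $JV_0\le C\lambda$. This reduces us to data, still called $w$, which equal a constant $w_*$ outside a square $S$ in the middle of the bottom face. In $\frac34Q\setminus\frac12Q$ we rescale $S$ along a truncated pyramid down to side $c/n$. These two regions contribute at most $C\lambda^qn^{2q-3}\le C\lambda^{4q/3}n^{-3}$.

Take $h:=C\sqrt\lambda$ in \eqref{ff}. We can arrange that $w(S)$ misses $Z$ and $\int_S|D\Pi(w)|^q\le C$. For $s\in[0,1]$ let
\[
H_s:=(1-s)w+s\big(\Pi(w)-\Pi(w_*)+w_*\big).
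\]
As $D\Pi$ has rank at most one, we have, with $y\in S$,
\begin{equation}\label{H}
J_yH\le C\lambda(1+|D\Pi(w)|),\qquad|\partial_sH|\,|D_yH|\le C\lambda^{3/2}(1+|D\Pi(w)|).
\end{equation}
The map $H_1$ takes values in a graph. For $s\in[1,2]$ we contract it to $w_*$ along geodesics in the universal cover of the graph; there all minors of $H$ vanish. The homotopy $H$ is Lipschitz and equals $w_*$ on $\partial S$.

Choose a simple path of the lattice $\frac1n\Z^3$ in $\frac12Q$, starting vertically at the tip of the pyramid, which visits the components of $A\cap\frac12Q$ in turn and runs back and forth in each. It can be taken with $L\approx n^3$ steps, of which at most $CN^2n$ are not well inside $A$. A tube of width $c/n$ around it is a $C$-bilipschitz image of $\frac1n(S\times[0,L])$. We place $H(y,2s/L)$ in the tube and set $V_0:=w_*$ elsewhere. As $L\approx\sqrt\lambda$, \eqref{H} gives $JV_0\le Cn^2\lambda(1+|D\Pi(w)|)$. Each step thus contributes at most $C\lambda^{4q/3}n^{-3}$, and \eqref{V0} follows.
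\end{proof}

\subsection{Approximation without gradient bounds}

\begin{proposition}\label{trunc}
Let $u\in W^{1,2}(\R^3;\R^m)$ have compact support and $Ju\in L^2$. Assume that $u$ is locally Lipschitz near a closed set $K$. Then there are Lipschitz maps $v_j$, and open sets $U_j$ contained in a fixed ball and disjoint from $K$, such that $v_j=u$ outside $U_j$ and $|U_j|+\int_{U_j}(Jv_j)^q\to0$.
\end{proposition}
\begin{proof}
For large $\lambda$ set
\[
E:=\{M(|Du|+Ju)>\lambda\},\qquad\nu:=\lambda^2\chi_E,\qquad G_k:=\{M\nu>2^k\}\quad(k\ge0).
\]
As $\lambda\to\infty$ we have $|G_0|\le C\lambda^2|E|\to0$. The set $E$ stays in a fixed ball and at a fixed positive distance from $K$, and $G_0$ lies within distance $o(1)$ of $E$. We shall modify $u$ only in $G_0$.

Fix a small absolute constant $\gamma$. For $k\ge3$ let $\delta_k:=c_1k^{-2}$, with $c_1$ small, and let $N_k$, $\Gamma_k$ be the corresponding constants of Proposition~\ref{place}.

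\step1{Choice of the grid and of the values on the faces}
Let $E'$ be the set of points of $E$ within distance $300r_0$ of its complement, with $r_0>0$ so small that $\lambda^{2q}|E'|\le\lambda^2|E|$. Put $f:=Ju+\lambda\chi_E+\lambda^2\chi_{E'}$. Then $\int_{G_0}f^q\to0$ as $\lambda\to\infty$.

Translate the dyadic grid by a uniform vector in the unit cube. Let $S_k:=\sum\ell(R)\int_{\partial R}f^q$, the sum being over all $R\in\calS_{N_k}(Q)$ with $Q$ a Whitney cube of $G_k$. The side of such an $R$ is comparable to $\dist(x,\partial G_k)/N_k$ for all $x\in R$. So only boundedly many sides can occur at a given point, whatever the translation, and Fubini's theorem gives $\mathbb ES_k\le C\int_{G_0}f^q$. We fix a translation for which
\begin{equation}\label{Sk}
S_k\le Ck^2\int_{G_0}f^q\qquad\text{for all }k\ge3,
\end{equation}
and for which $u$ restricts to a Sobolev map, with derivative given by $Du$, on all dyadic planes.

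Let $\calW$ be the finite family of Whitney cubes of $E$ with side at least $r_0$. A sufficiently fine mollification $\tilde u$ of $u$ satisfies
\[
\fint_{3W}\Big(|D\tilde u|+J\tilde u+\frac{|\tilde u-u_{3W}|}{\ell(W)}\Big)\le C\lambda\qquad\text{for }W\in\calW .
\]
By Lemma~\ref{generic} we may assume that $\tilde u\circ\Psi$ has length at most $C\lambda\ell(W)$ on the edges of $W$ and area at most $C\lambda\ell(W)^2$ on its faces, and is within $C\lambda\ell(W)$ of $u_{3W}$ at its vertices. We reparametrize the edges at constant speed and fill the faces by Lemma~\ref{square}. Together with the precise representative of $u$ on $\R^3\setminus E$, this defines a $C\lambda$-Lipschitz map, by the usual Poincar\'e estimates. Let $v^0$ be a $C\lambda$-Lipschitz extension to $\R^3$. Outside the interiors of the cubes of $\calW$ we have $Jv^0\le Cf$ almost everywhere, and the same holds for the tangential Jacobian on dyadic planes.

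\step2{A weight}
Let $\varrho:=1+\nu+\sum_{k\ge1}2^kk^{-2}\chi_{G_k}\le C\lambda^2$. For each Whitney cube $Q$ of $G_k$,
\begin{equation}\label{rho}
\varrho_Q\le C2^k .
\end{equation}
Indeed, $300Q$ contains a point outside $G_k$. So $\nu$ has mean at most $C2^k$ on $3Q$ and on all larger cubes which meet $Q$. The weak $L^1$ inequality gives $|G_l\cap Q|\le C2^{k-l}|Q|$ for $l>k$, and \eqref{rho} follows by summation.

\step3{Enlargement of the cubes of $\calW$}
We define a finite tree of dyadic cubes, called blocks. The first ones are the Whitney cubes of $G_0$ which contain a cube of $\calW$. On them $1\le\varrho_R\le C$. A block $R$ is \emph{empty} if it contains no cube of $\calW$. Otherwise it is \emph{terminal} if $\varrho_R\ge\lambda^{2-\gamma}$, and \emph{active} if not.

The \emph{level} of an active block $R$ is the least $k\ge3$ with $2^kk^{-2}\ge16\varrho_R$. Then $2^k\le32k^2\varrho_R<\lambda^2$, so that $E\subset G_k$. Let $Q_i$ be the Whitney cubes of $G_k$ containing some $W\in\calW$ with $W\subset R$. As $\varrho>\varrho_R$ on $G_k$, no $Q_i$ contains $R$, and hence $Q_i\subset R$. The children of $R$ are the cubes $R'\in\calS_{N_k}(Q_i)$. For $W\subset Q_i$, \eqref{rho} gives $|W|/|Q_i|\le Ck^2\lambda^{-\gamma}$. Since $k\le C\log\lambda$, this is less than $N_k^{-3}$ for large $\lambda$. So each $W\subset R$ lies in a child, and the boundary of a block never enters a cube of $\calW$.

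The children satisfy $\varrho_{R'}\ge2^kk^{-2}\ge16\varrho_R$. Thus levels increase strictly along branches, and the tree is finite. Put $t_{R'}^3:=(1-\delta_k)\varrho_{R'}/\varrho_R\ge8$. By \eqref{rho}, the conditions \eqref{demand} hold in $R$ if $c_1$ is small. Proposition~\ref{place} provides maps $\phi_{R'}:R'\to R$ and an associated reparametrization of $R$.

For a block $R$ let $\hat\phi_R$ be the composition of the maps $\phi_{R''}$ along its branch. It has type $(T_R,\gamma\log T_R)$ and $\det D\hat\phi_R\ge T_R^3$, where $T_R\ge1$ is the product of the $t_{R''}$. Since $\sum\delta_k<\infty$,
\begin{equation}\label{T}
c\varrho_R\le T_R^3\le\varrho_R .
\end{equation}
In a terminal block we apply Lemma~\ref{elastic} with $\delta=1/2$ to $\varrho/\varrho_R\le C\lambda^\gamma$, and obtain a map $\psi_R$. By \eqref{T}, $\hat\phi_R\circ\psi_R$ has type $(\lambda^{2/3},C\gamma\log\lambda)$, and its determinant is at least $c\lambda^2$ on $E\cap R$. We take $\gamma\le1/28$ so small that $C\gamma\le\beta$.

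Now compose $v^0$ with $\psi_R^{-1}$ in the terminal blocks, and then with the associated reparametrizations, from the leaves to the roots. In each set $\hat\phi_R(\psi_R(W))$, with $W\in\calW$ contained in the terminal block $R$, replace the result by the extension from Lemma~\ref{cube}. Here both domain and target are rescaled by $\ell(W)$. This gives a Lipschitz map $v$, equal to $u$ outside $G_0$.

\step4{Estimate of the minors}
We estimate $\int_{G_0}(Jv)^q$. The sets just filled contribute at most $C\lambda^2\sum|W|\le C\lambda^2|E|$. By \eqref{weight}, the rest of the terminal blocks, the empty blocks and the complement of the first blocks contribute at most $C\int_{G_0}f^q$.

There remain the sets $\hat\phi_R(R)\setminus\bigcup_{R'}\hat\phi_{R'}(R')$, with $R$ active and $R'$ its children. There $v$ uses only the values of $v^0$ on $R\setminus\bigcup R'$ and on the surfaces $\partial R'$. By \eqref{weight}, for $R$ of level $k$ the contribution is at most
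\[
CT_R^{-1/4}\,\Gamma_k^7\Big(\int_Rf^q+\sum_{R'}\ell(R')\int_{\partial R'}f^q\Big).
\]
Blocks of the same level do not overlap, and $T_R^3\ge c2^kk^{-2}$. With \eqref{Sk}, the sum over all active blocks is therefore at most
\[
C\sum_{k\ge3}(2^{-k}k^2)^{1/12}\,e^{C\log^2k}\,k^2\int_{G_0}f^q\le C\int_{G_0}f^q .
\]
We conclude by letting $\lambda\to\infty$.
\end{proof}

The same changes of variables improve an $L^q$ bound to a pointwise one.

\begin{proposition}\label{sup}
Let $v$ be smooth near a cube $Q$, with $\fint_Q(Jv)^q\le\mu^q$ and $Jv\le\mu$ on $\partial Q$, where $\mu>0$. Then there is a smooth $v'$, equal to $v$ near $\partial Q$, with $Jv'\le C\mu$ on $Q$.
\end{proposition}
\begin{proof}
By scaling, $Q$ is the unit cube and $\mu=1$. Let $\Theta(A)\le A$ be the infimum of the constants for which the assertion holds under the further assumption $Jv\le A$ on $Q$. It suffices to show that $\Theta(A)\le C+\Theta(A)/2$, with $C$ independent of $A$.

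We shall smooth a composition $v\circ\Phi$, with $v$ smooth and $\Phi$ Lipschitz, by mollifying $\Phi$. This preserves the identity near $\partial Q$, and
\begin{equation}\label{moll}
J(v\circ\Phi_\sigma)(x)\le Jv(\Phi_\sigma(x))\,\Lip(\Phi|_{B(x,\sigma)})^2 .
\end{equation}
Choose a slightly smaller cube $Q'$ with $Jv\le2$ on $Q\setminus Q'$. Compose $v$ with the map which dilates $\frac12Q'$ onto $Q'$ and projects $Q'\setminus\frac12Q'$ radially onto $\partial Q'$, and smooth. We may thus assume that $f:=\chi_QJv$ obeys $\int f^q\le C$ and $f\le CA$, with $f\le C$ outside $\frac23Q$.

For a large absolute constant $K$, the set $G:=\{M(f^q)>K^q\}$ lies in $\frac34Q$ and $|G|\le CK^{-q}$. Let $Q_i$ be the finitely many Whitney cubes of $G$ such that $10Q_i$ meets $\{f\ge2K\}$. Take $N$ and $\Gamma$ from Proposition~\ref{place} with $\gamma:=1/14$ and $\delta:=K^{-q}$. Apply Lemma~\ref{faces} to the subdivided Whitney family, with $\calQ':=\bigcup_i\calS_N(Q_i)$. The resulting map $v_1$ satisfies $Jv_1\le CA$, and $Jv_1\le CK$ outside the $Q_i$. On each $R\in\calQ'$ it satisfies the hypotheses of the proposition with
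\[
\mu_R:=C\Big(K^q+\fint_{3R}f^q\Big)^{1/q},\qquad\text{where}\quad\sum_{R\subset Q_i}\mu_R^q|R|\le CK^q|Q_i| .
\]
The constants here do not depend on $K$. For large $K$ we have $Jv_1\le A\mu_R$. By the definition of $\Theta$, we can modify $v_1$ in the interior of each $R$ to a smooth $v_2$ with $Jv_2\le(\Theta(A)+1)\mu_R$ there.

Set $t_R^3:=c\mu_R^q$. For small $c$ and large $K$, we have $t_R\ge2$ and \eqref{demand} holds in $\frac45Q$. Let $\Phi$ be the associated reparametrization. On $\phi_R(R)$ its Lipschitz constant is locally at most $t_R^{-13/14}$, and
\[
(\Theta(A)+1)\,\mu_R\,t_R^{-13/7}\le CK^{-1/12}(\Theta(A)+1)\le\tfrac12(\Theta(A)+1).
\]
All other points, including those of $\partial\phi_R(R)$, are sent to points where $Jv_2\le C_K$, and $\Lip(\Phi)\le C\Gamma$. By \eqref{moll} and continuity of $Jv_2$, for small $\sigma$ we get $J(v_2\circ\Phi_\sigma)\le C_K+\Theta(A)/2$.
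\end{proof}

\subsection{Global construction}

\begin{proof}[Proof of Theorem~\ref{main}]
In the first three steps $u\in W^{1,2}(\R^3;\R^m)$ is any compactly supported map with $Ju\in L^2$, and $\eps\in(0,1)$.

\step1{Choice of the local scale}
Let
\[
r(x):=\sup\Big\{s\le\eps:\ s^{2q-3}\int_{B(x,s)}(Ju)^q\le\eps^{2q}\Big\}.
\]
Since $2q>3$, the function $r$ is $1$-Lipschitz and bounded away from zero. It equals $\eps$ outside a compact set. Where $r<\eps$ the constraint holds with equality, so that
\begin{equation}\label{rmax}
\eps^2/r^2\le1+C\big(M((Ju)^q)\big)^{1/q}.
\end{equation}
The maximal dyadic cubes with $100\ell(Q)\le\min_Qr$ form a graded family $\calQ$. On each of them $r$ is comparable to $\ell(Q)$, and $\fint_{3Q}(Ju)^q\le C(\eps/\ell(Q))^{2q}$. Below, $\calQ'$ consists of the cubes meeting a large ball. All the maps we construct in Step~2 vanish near the other cubes.

For $\eta\in(0,1/2]$ we define a $C_\eta$-Lipschitz map $P_\eta$ which sends each cube into itself. First dilate $\eta Q$ onto $Q$ and project $Q\setminus\eta Q$ radially onto $\partial Q$. Then do the same in each face $F$, extending to $Q$ homogeneously from its center. Let $\Sigma_\eta$ be the union of the cubes $\eta Q$ and of the cones over the squares $\eta F$. Then $P_\eta$ maps the complement of $\Sigma_\eta$ into the $1$-skeleton, and $\Sigma_\eta\cap Q$ is covered by $C/\eta$ balls of radius $\eta\ell(Q)$.

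\step2{A smooth map with pointwise bounded minors}
Let $L_Q:=\fint_{10Q}|Du|$ and $P:=P_{1/2}$. By Lemma~\ref{generic} and the remark after it, we find $\Psi$ such that $\tilde u:=u\circ\Psi$ has the following properties. The map $\tilde u\circ P$ has finite energy, and
\begin{equation}\label{avg}
\fint_Q\big(J(\tilde u\circ P)\big)^q\le C(\eps/\ell(Q))^{2q}.
\end{equation}
On each edge of $Q$, $\tilde u$ is a $W^{1,2}$ curve of length at most $C\ell(Q)L_Q$. Its values there lie in the essential range of $u|_{3Q}$, within distance $C\ell(Q)L_Q$ of $u_{3Q}$.

On each edge write $\tilde u=\alpha\circ\sigma$, where $\sigma$ is an increasing $W^{1,2}$ homeomorphism of the edge and $\alpha$ is $CL_Q$-Lipschitz. For instance, take $\sigma'$ proportional to $|\tilde u'|+\fint|\tilde u'|$. Let $\chi$ be a cutoff which vanishes near $\Sigma_{1/2}$ and equals one in each $Q$ within distance $c\ell(Q)$ of the $1$-skeleton. Set
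\[
u':=\tilde u\circ P\ \text{ on }\Sigma_{1/2},\qquad u':=\alpha\big((1-\chi)\,\sigma\circ P+\chi P\big)\ \text{ elsewhere}.
\]
The convex combination is taken within a single edge. Then $u'\in W^{1,2}$, and $Ju'=0$ outside $\Sigma_{1/2}$. Moreover $|Du'|\le CL_Q$ on $Q\cap\{\chi=1\}$.

Apply Proposition~\ref{trunc} to $u'$, with $K$ a closed neighborhood of the $1$-skeleton of width $c\ell(Q)$ in the interior of $\{\chi=1\}$, and mollify. The minors of the mollifications of a Lipschitz map converge in $L^q$, so we get a smooth map which still obeys \eqref{avg}. Next apply Lemma~\ref{faces} with a small absolute $\kappa$, and then Proposition~\ref{sup} in each cube. The result is a smooth, compactly supported $v_1$ with
\[
Jv_1\le C\eps^2/r^2\quad\text{on }\R^3 .
\]
In some neighborhood of the edges of $Q$ we have $|Dv_1|\le C\max L_{Q'}$, and $v_1$ is within $\eps$ of the values of $\tilde u$ on the edges of the cubes $Q'$. Here $Q'$ runs through the cubes touching $Q$.

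\step3{Recovery of the gradient bound}
Choose a smooth $\tilde r$, constant outside a compact set, with $cr\le\tilde r\le r/10$ and $|D\tilde r|+\tilde r|D^2\tilde r|\le C$. The covering hypothesis of Proposition~\ref{flow} holds for $\tilde r$ and $\Sigma_\eta$, with $C_0$ independent of $\eta$. Fix the corresponding $\eta$. Let $v_0$ be the composition of $v_1$ with a sufficiently fine mollification of $P_\eta$. Then $Jv_0\le C\eps^2/\tilde r^2$, and outside $\Sigma_\eta$ the map $v_0$ inherits the bounds which $v_1$ satisfies near the edges. We regard these data as defined on a large torus and apply Proposition~\ref{flow}. This yields a smooth $v$ such that, for all $x$ in a prescribed ball and $B:=B(x,r(x))$,
\begin{equation}\label{weak}
\begin{gathered}
Jv(x)\le C\frac{\eps^2}{r(x)^2},\qquad|Dv(x)|+\frac{|v(x)-u_B|}{r(x)}\le C\Big(\frac\eps{r(x)}+\fint_B|Du|\Big),\\
\dist\big(v(x),\text{essential range of }u|_B\big)\le C\eps .
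\end{gathered}
\end{equation}

\step4{Strong convergence for $\Omega=\R^3$}
Let now $u$ be as in the theorem. Translating $\calN$, we assume $u(\infty)=0$. Constants may from now on depend on $\calN$. Put
\[
f:=1+M|Du|+\big(M((Ju)^q)\big)^{1/q}.
\]
Since $q<2$, we have $f-1\in L^2$. We apply Steps 1--3 to $\chi u$, where $\chi$ is a cutoff equal to one on $B_{R+1}$. This map has finite energy because $u$ is bounded. On $B_R$ the quantities in \eqref{weak} do not depend on $\chi$, and with \eqref{rmax} we obtain
\begin{equation}\label{dom}
|Dv|+Jv\le Cf,\qquad|v-u|\le C\eps f,\qquad\dist(v,\calN)\le C\eps .
\end{equation}
For fixed $\eps$ and large $|x|$ we have $r(x)=\eps$, while $u_B$ and $\fint_B|Du|$ tend to zero. So $|v|\le C\eps$ on $\partial B_R$ if $R$ is large, depending on $\eps$.

Let $\lambda\ge1$ and $E:=\{M|Du|>\lambda\}$, and let $w$ be a bounded $C\lambda$-Lipschitz map equal to $u$ outside $E$. Then $Dw\in L^2$, $w\in L^6$, and $w\to0$ uniformly at infinity. Let $\tau:\R^m\to\R^m$ be smooth and $C$-Lipschitz, with $\tau(y)=y$ for $|y|\le\delta$ and $\tau(y)=0$ for $|y|\ge2\delta$. Set
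\[
z:=v+\tau(w-v)\ \text{ in }B_R,\qquad z:=w\ \text{ outside }B_R .
\]
For small $\delta$, smaller $\eps$ and large $R$, the map $z$ is Lipschitz and stays in a tubular neighborhood of $\calN$. Let $\pi$ be the nearest point projection onto $\calN$, and define
\[
A:=\{C\eps f>\delta\}\cup\{0<|w-u|\le3\delta\}\cup(E\setminus B_R).
\]
By \eqref{dom}, $z=u$ outside $E\cup A$ and $z=v$ on $E\setminus A$. On $A$ we have $|Dz|+Jz\le C\lambda^2f$, because $Dz=({\rm Id}-D\tau)Dv+D\tau\,Dw$ in $B_R$. Hence
\[
\int_{\R^3}|D(\pi\circ z)-Du|^2+|\Lambda^2D(\pi\circ z)-\Lambda^2Du|^2\le C\int_Ef^2+C\lambda^4\int_Af^2 .
\]
We choose, in this order, $\lambda$ large, $\delta$ small, $\eps$ small and $R$ large. Then the right-hand side and $|E\cup A|$ are as small as we wish.

Finally we multiply $z$ by a cutoff $\chi(x/L)$ with $L\gg R$, mollify, and compose with $\pi$. As $L\to\infty$ and the mollification parameter tends to zero, the gradients of these maps are uniformly bounded, and they converge to $D(\pi\circ z)$ in $L^2$ because $w\in L^6$. So their minors converge in $L^2$ as well. A diagonal sequence satisfies (i)--(iii).

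\step5{Bounded domains}
By \cite[Theorem~3.1]{CFI} there is a bilipschitz map of a neighborhood of $\partial\Omega$ which fixes $\partial\Omega$ and carries its inner part onto its outer part. Composing with its inverse, we extend $u$ to a finite energy map into $\calN$ on a neighborhood of $\overline\Omega$. We multiply this map by a cutoff equal to one near $\overline\Omega$, and define $f$, $v$ and $w$ from the product. For small $\eps$, \eqref{dom} holds on a fixed neighborhood of $\overline\Omega$. The argument of Step~4 applies on this neighborhood, without the modifications at infinity.
\end{proof}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{BPVS15}
\bibitem[AK10]{AK} D.~Auckly and L.~Kapitanski. The Pontrjagin--Hopf invariants for Sobolev maps. \emph{Commun. Contemp. Math.} 12 (2010).
\bibitem[Bet91]{Be} F.~Bethuel. The approximation problem for Sobolev maps between two manifolds. \emph{Acta Math.} 167 (1991).
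\bibitem[BL01]{BL} H.~Brezis and Y.~Li. Topology and Sobolev spaces. \emph{J. Funct. Anal.} 183 (2001).
\bibitem[BPVS15]{BPVS} P.~Bousquet, A.~C. Ponce and J.~Van Schaftingen. Strong density for higher order Sobolev spaces into compact manifolds. \emph{J. Eur. Math. Soc.} 17 (2015).
\bibitem[BZ88]{BZ} F.~Bethuel and X.~Zheng. Density of smooth functions between two manifolds in Sobolev spaces. \emph{J. Funct. Anal.} 80 (1988).
\bibitem[CFI23]{CFI} S.~Conti, M.~Focardi and F.~Iurlano. Approximation of $SBV$ functions with possibly infinite jump set. arXiv:2309.16557.
\bibitem[DPR16]{DPR} G.~De Philippis and F.~Rindler. On the structure of $\mathcal A$-free measures and applications. \emph{Ann. of Math.} 184 (2016).
\bibitem[DRS10]{DRS} L.~Diening, M.~R\r{u}\v{z}i\v{c}ka and K.~Schumacher. A decomposition technique for John domains. \emph{Ann. Acad. Sci. Fenn. Math.} 35 (2010).
\bibitem[EH89]{EH} K.~Ecker and G.~Huisken. Mean curvature evolution of entire graphs. \emph{Ann. of Math.} 130 (1989).
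\bibitem[EM92]{EM} M.~J. Esteban and S.~M\"uller. Sobolev maps with integer degree and applications to Skyrme's problem. \emph{Proc. Roy. Soc. London A} 436 (1992).
\bibitem[Est86]{Es} M.~J. Esteban. A direct variational approach to Skyrme's model for meson fields. \emph{Comm. Math. Phys.} 105 (1986).
\bibitem[FF60]{FF} H.~Federer and W.~H. Fleming. Normal and integral currents. \emph{Ann. of Math.} 72 (1960).
\bibitem[FK19]{FK} J.~Fischer and O.~Kneuss. Bi-Sobolev solutions to the prescribed Jacobian inequality in the plane with $L^p$ bounds and applications to nonlinear elasticity. \emph{J. Differential Equations} 266 (2019).
\bibitem[G\'as26]{Ga} A.~G\'asp\'ar. Solution of Laczkovich's Lipschitz mapping problem. arXiv:2610.38834.
\bibitem[GHY09]{GHY} M.~Giaquinta, M.-C. Hong and H.~Yin. A new approximation of relaxed energies for harmonic maps and the Faddeev model. arXiv:0911.4224.
\bibitem[GLZ25]{GLZ} A.~Guerra, X.~Lamy and K.~Zemas. Global minimality of the Hopf map in the Faddeev--Skyrme model with large coupling constant. arXiv:2507.10686.
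\bibitem[Gut05]{Gu} L.~Guth. \emph{Area-contracting maps between rectangles}. PhD thesis, MIT, 2005.
\bibitem[LS77]{LS} R.~C. Lyndon and P.~E. Schupp. \emph{Combinatorial group theory}. Springer, 1977.
\bibitem[LTW23]{LTW} M.-C. Lee, L.-F. Tam and J.~Wan. Rigidity of area non-increasing maps. arXiv:2312.10940.
\bibitem[LY04]{LY} F.~Lin and Y.~Yang. Existence of energy minimizers as stable knotted solitons in the Faddeev model. \emph{Comm. Math. Phys.} 249 (2004).
\bibitem[MM68]{MM} A.~Meir and L.~Moser. On packing of squares and cubes. \emph{J. Combinatorial Theory} 5 (1968).
\bibitem[Mos65]{Mo} J.~Moser. On the volume elements on a manifold. \emph{Trans. Amer. Math. Soc.} 120 (1965).
\bibitem[QP26]{QS} \emph{Quasisymmetric parametrizations and ambient extensions for chord-arc hypersurfaces with small constant}. Preprint, arXiv:2612.41019.
\bibitem[SU83]{SU} R.~Schoen and K.~Uhlenbeck. Boundary regularity and the Dirichlet problem for harmonic maps. \emph{J. Differential Geom.} 18 (1983).
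\bibitem[TW04]{TW} M.-P. Tsui and M.-T. Wang. Mean curvature flows and isotopy of maps between spheres. \emph{Comm. Pure Appl. Math.} 57 (2004).
\bibitem[Wan24]{Wan} J.~Wan. Sharp interior gradient estimate for area decreasing graphical mean curvature flow in arbitrary codimension. arXiv:2407.05602.
\bibitem[Wang02]{Wa} M.-T. Wang. Long-time existence and convergence of graphic mean curvature flow in arbitrary codimension. \emph{Invent. Math.} 148 (2002).
\end{thebibliography}
\end{document}
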